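\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{assump}[thm]{Assumption}
\newtheorem{defn}[thm]{Definition}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb{R}}
\newcommand\HH{\mathbb{H}}
\newcommand\EE{\mathbb{E}}
\newcommand\fm{\mathfrak{m}}
\newcommand\sF{\mathscr{F}}
\newcommand\sH{\mathscr{H}}
\newcommand\sK{\mathscr{K}}
\newcommand\sL{\mathscr{L}}
\newcommand\sM{\mathscr{M}}
\newcommand\sP{\mathscr{P}}
\newcommand\sX{\mathscr{X}}
\newcommand\eps{\varepsilon}
\newcommand{\osc}{\operatornamewithlimits{osc}}

\begin{document}

\title[Markovian projection with measurable coefficients]{Markovian projection and weak uniqueness for diffusions with measurable and boundary-degenerate coefficients}
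\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider diffusion operators with merely measurable coefficients which are either locally uniformly elliptic on $\RR^n$ or degenerate like the Heston operator along the boundary of a half-space. We prove that each probability solution to the forward equation, for which the coefficients are integrable, is the family of marginals of exactly one Markov solution to the martingale problem. This solution is strong Markov, its value functions are H\"older continuous up to the degenerate boundary, and it has the martingale representation property. Thus the Markovian projection of an It\^o process of this type is well defined without any continuity hypothesis. We also prove that weak uniqueness fails in the plane for uniformly elliptic, time-dependent coefficients.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
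Diffusions with discontinuous coefficients have been studied for more than fifty years through the operator
\begin{equation}\label{eq:L}
\sL u=u_t+\tfrac12a^{ij}(t,z)u_{z_iz_j}+b^i(t,z)u_{z_i}
\end{equation}
and its martingale problem \cite{SV}. Nadirashvili \cite{Nad} and Safonov \cite{Saf} showed that, in dimension $n\geq3$, this problem can have several solutions even if $a$ is uniformly elliptic and $b=0$.

Measurable coefficients arise naturally in the following way. Given an It\^o process $dZ_t=\beta_t\,dt+\sigma_t\,dW_t$, set
\begin{equation}\label{eq:projection}
a(t,z)=\EE[\sigma_t\sigma_t^\top\mid Z_t=z],\qquad b(t,z)=\EE[\beta_t\mid Z_t=z].
\end{equation}
By the mimicking theorem of Krylov \cite{Kr85} and Gy\"ongy \cite{Gy}, extended by Brunick and Shreve \cite{BS}, some solution to the martingale problem for $\sL$ has the same one-dimensional marginals as $Z$. It is called a \emph{Markovian projection} of $Z$ and is a basic tool in the calibration of volatility models. Despite this name, the theorem asserts neither that the solution is a Markov process nor that it is unique.

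Feehan and Pop developed a regularity theory for operators which, like that of Heston \cite{He}, degenerate along the boundary of a half-space \cite{FP13,FP17}. In \cite{FP15} they proved uniqueness and the strong Markov property of the projection in that setting, assuming that the functions \eqref{eq:projection} are H\"older continuous. In general, however, conditional expectations are only measurable.

In this article we remove the continuity hypothesis. In every dimension, and in both the non-degenerate and the boundary-degenerate case, we prove:
\begin{enumerate}
\item Existence and uniqueness of a Markov solution with given marginals;
\item H\"older continuity of its value functions up to the degenerate boundary, and the strong Markov property;
\item The martingale representation property.
\end{enumerate}
We then show that uniqueness needs both the marginals and the Markov property, already when $n=2$, by proving:
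\begin{enumerate}
\item[(4)] Failure of weak uniqueness in the plane for uniformly elliptic coefficients which depend on time.
\end{enumerate}

\subsection{Summary of main results}

\subsubsection{Mathematical preliminaries}
Write $z=(x,y)\in\RR^{n-1}\times\RR$ and $\bar\HH=\{y\geq0\}$. We treat two state spaces simultaneously:
\[
\sX=\RR^n\ \text{ with }\ \vartheta(z)=1,\qquad\text{or}\qquad \sX=\bar\HH\ \text{ with }\ \vartheta(z)=y.
\]
Points of $E:=(0,\infty)\times\sX$ are denoted by $\zeta=(t,z)$, and $E_T:=(0,T)\times\sX$.

\begin{assump}\label{as}
The coefficients $a$ and $b$ are Borel functions on $E$, and $a$ is symmetric. For each compact $K\subset E$ there is $\nu\in(0,1]$ such that, on $K$,
\begin{enumerate}
\item $\nu\vartheta I\leq a\leq\nu^{-1}\vartheta I$ and $|b|\leq\nu^{-1}$;
\item if $\sX=\bar\HH$, then $b^n\geq\nu$ wherever $y\leq\nu$.
\end{enumerate}
\end{assump}

We do not impose a Feller condition, so the process may reach $\{y=0\}$.

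\begin{defn}[Admissible marginals]
A weakly continuous family $\mu=(\mu_t)_{t\geq0}$ of probability measures on $\sX$ is \emph{admissible} if the measure $\fm:=dt\,\mu_t(dz)$ satisfies
\begin{gather}
\int_{E_T}(|a|+|b|)\,d\fm<\infty,\quad\forall\,T>0,\label{eq:integrable}\\
\int_E\sL\phi\,d\fm=0,\quad\forall\,\phi\in C_0^\infty((0,\infty)\times\RR^n).\label{eq:forward}
\end{gather}
\end{defn}

Let $X$ be the coordinate process on $\Omega:=C([0,\infty);\sX)$, with natural filtration $(\sF_t)$. A probability measure on $\Omega$ \emph{solves the martingale problem from time $t$} if
\[
M_s:=X_s-X_t-\int_t^sb(s',X_{s'})\,ds',\quad s\geq t,
\]
is a local martingale with $d\langle M\rangle_s=a(s,X_s)\,ds$. We write $\sP(\mu)$ for the set of solutions from time $0$ under which $X_t$ has law $\mu_t$ for all $t$. For $\zeta=(t,z)\in E$, we write $\sM(\zeta)$ for the set of solutions from time $t$ with $X_s=z$ for $s\leq t$. A law is \emph{Markov} if $\EE[f(X_T)\mid\sF_t]=\EE[f(X_T)\mid X_t]$ a.s.\ for all $t<T$ and $f\in C_b(\sX)$.

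\subsubsection{Markov solutions with given marginals}
Our main result is the following.

\begin{thm}[Existence and uniqueness]\label{thm:main}
If $\mu$ is admissible, then $\sP(\mu)$ contains exactly one Markov law.
\end{thm}

We denote this law by $P^\mu$.

\begin{thm}[H\"older continuity and the strong Markov property]\label{thm:holder}
Let $T>0$ and let $F$ be measurable with respect to $\sigma(X_s:s\geq T)$, with $|F|\leq1$. There is a continuous function $u:E_T\to[-1,1]$ such that, under $P^\mu$ and for every $(\sF_{t+})$-stopping time $\tau$,
\begin{equation}\label{eq:strong}
\EE[F\mid\sF_{\tau+}]=u(\tau,X_\tau)\quad\text{a.s. on }\{0<\tau<T\}.
\end{equation}
For each compact $K\subset E_T$ we have $\|u\|_{C^\alpha(K)}\leq C$. Here $\alpha>0$ and $C$ depend only on $n$, $K$, a compact neighborhood $K'$ of $K$ in $E_T$, and the constant $\nu$ for $K'$.
\end{thm}

\begin{thm}[Martingale representation]\label{thm:rep}
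Let $0<s<T$. Every $F\in L^2(\sF_T,P^\mu)$ can be written as
$F=\EE[F\mid\sF_s]+\int_s^Th_t\cdot dM_t$,
where $h$ is predictable and $\EE\int_s^Th_t\cdot a(t,X_t)h_t\,dt<\infty$.
\end{thm}

By It\^o's formula, the marginals of an It\^o process satisfy \eqref{eq:forward} with the coefficients \eqref{eq:projection}. The three theorems therefore give the following.

\begin{cor}[Markovian projection]\label{cor:mimic}
Let $dZ_t=\beta_t\,dt+\sigma_t\,dW_t$ be an It\^o process in $\sX$ with $\EE\int_0^T(|\beta_t|+|\sigma_t|^2)\,dt<\infty$ for all $T$. Suppose that the functions \eqref{eq:projection} have versions satisfying Assumption \ref{as}. Then exactly one Markov solution to the martingale problem for $\sL$ has the one-dimensional marginals of $Z$. It has the properties stated in Theorems \ref{thm:holder} and \ref{thm:rep}.
\end{cor}

Such versions exist, for example, if $\nu\vartheta(Z_t)I\leq\sigma_t\sigma_t^\top\leq\nu^{-1}\vartheta(Z_t)I$ and $|\beta_t|\leq\nu^{-1}(1+|Z_t|)$ and, in the half-space, $\beta^n_t\geq\nu$ whenever $Z^n_t\leq\nu$.

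\subsubsection{Non-uniqueness in the plane}

\begin{thm}[Failure of weak uniqueness for $n=2$]\label{thm:plane}
Let $G\Subset(0,\infty)\times\RR^2$ be an open ball. There are Borel functions $a_1,a_2:(0,\infty)\times\RR^2\to[\frac1{14},14]$, equal to $1$ outside $G$, such that
\[
dX^i_t=\sqrt{a_i(t,X_t)}\,dW^i_t,\quad i=1,2,\qquad X_0=0,
\]
has a continuum of strong Markov weak solutions with pairwise distinct families of marginals. It also has two weak solutions with different laws and the same marginals.
\end{thm}

\subsection{Connections with previous research}

\subsubsection{Connections with work of Feehan and Pop}
In \cite{FP17}, Feehan and Pop put a boundary-degenerate operator in variational form by means of a weight comparable to $y^{\beta-1}$, and prove H\"older continuity up to the boundary by Moser iteration. This requires $a/y$ to be Lipschitz and the drift to have a particular structure. We keep the variational approach, but take the weight to be $\fm$, the law of the process itself. The forward equation then replaces integration by parts, and the coefficients are never differentiated. As in \cite{FP17}, the geometry is that of Daskalopoulos and Hamilton \cite{DH} and Koch \cite{Koch}, and no boundary condition is imposed.

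With H\"older continuous coefficients, uniqueness holds among all weak solutions \cite{FP15}. With measurable coefficients it need not, and Theorem \ref{thm:main} identifies a class in which it survives.

\subsubsection{Connections with other closely related work}
The superposition principle of Figalli \cite{Fi} and Trevisan \cite{Tr} gives $\sP(\mu)\neq\varnothing$, but not the Markov property. Krylov's selection theorem \cite{Kr73,SV} gives Markov solutions, but does not prescribe their marginals. Rehmeier and R\"ockner \cite{RR} obtain both under an extremality hypothesis on the marginals. For real-valued martingales, the Markov mimicking problem was solved by Kellerer \cite{Ke} and Lowther \cite{Lo}. In higher dimensions, Pammer, Robinson, and Schachermayer \cite{PRS} prove existence after a Gaussian regularization of the marginals, and give degenerate examples in which existence fails. We know of no earlier proof of either half of Theorem \ref{thm:main} for $n\geq2$, even for uniformly elliptic $a$ and $b=0$.

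For bounded, measurable, uniformly elliptic coefficients, weak uniqueness holds if $n=1$, and if $n=2$ and $a$ does not depend on time; see \cite{Kr04,SV}. It fails if $n\geq3$ \cite{Nad,Saf}. To our knowledge the remaining case, settled by Theorem \ref{thm:plane}, was open.

Our H\"older estimate rests on the theory of Krylov and Safonov \cite{KS}. Degenerate versions of that theory are due to Daskalopoulos and Lee \cite{DL}, Zhang and Du \cite{ZD}, and Hao and Zhang \cite{HZ}. We also use the following existing ideas. Boubel and Juillet \cite{BJ} make a process Markov by restarting it at finitely many times. Adjoint solutions serve as weights in \cite{AL,Es,FS}. Changes of measure by orthogonal martingales underlie the theorem of Jacod and Yor \cite{JY}. Our energy identity is justified in the manner of Constantin, E, and Titi \cite{CET}. Theorem \ref{thm:plane} uses convex integration \cite{MS} with a staircase laminate in the sense of Faraco \cite{Fa}; see \cite{CGSW} for a related treatment of a first-order equation.

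\subsection{Mathematical highlights and guide to the article}
In \S\ref{sec:occupation} we prove an occupation estimate which is uniform up to the degenerate boundary. In \S\ref{sec:existence} we restart an arbitrary element of $\sP(\mu)$ at the rings of a fast Poisson clock, and show that every limit is Markov.

The central step is the Poincar\'e inequality of \S\ref{sec:poincare}. If a value function oscillated mainly through a martingale orthogonal to $M$, then a change of measure would produce another solution to the same martingale problem which almost never visits a certain small cylinder. The occupation estimate forbids this. It follows that value functions have one derivative in $L^2(\fm)$, which is exactly what the energy argument in \S\ref{sec:uniqueness} requires.

We prove Theorem \ref{thm:plane} in \S\ref{sec:plane}. Appendix \ref{sec:aux} contains two routine arguments.

\subsection{Notation and conventions}
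Assumption \ref{as} is always in force. We write $\langle p,q\rangle_a=p\cdot aq$ and $|p|_a^2=\langle p,p\rangle_a$. The symbol $\nabla$ refers to $z$, and $|\Gamma|$ is the Lebesgue measure of $\Gamma$. In integrals along paths, functions on $E$ are evaluated at $(s,X_s)$.

In local estimates we fix a compact set $K$ and a compact neighborhood $K'$ of it, in $E$ or in $E_T$. We take $r_0\in(0,1]$ so small that all cylinders which occur lie in $K'$ and $5r_0^2\leq\nu$, where $\nu$ is the constant for $K'$. The positive constants $c$ and $C$ may depend on $n$, $\nu$, and $r_0$.

\section{Occupation estimates up to the degenerate boundary}\label{sec:occupation}

For $z\in\sX$ and $r>0$, set $\rho(z,r):=r\sqrt{r^2+\vartheta(z)}$ and
\[
B_r(z):=\{z'\in\sX:|z'-z|<\rho(z,r)\},\qquad Q_r(t,z):=[t,t+r^2)\times B_r(z).
\]
Each $B_r(z)$ contains half of the corresponding Euclidean ball. We have $\rho\geq r^2$ and $\rho\geq r\sqrt\vartheta$, and $A\rho(z,r)\leq\rho(z,Ar)\leq A^2\rho(z,r)$ for $A\geq1$. Moreover,
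\begin{equation}\label{eq:rho}
\tfrac12\rho(z,r)\leq\rho(z',r)\leq2\rho(z,r),\quad\forall\,z'\in B_r(z).
\end{equation}
Indeed, the numbers $\lambda=\rho(z,r)/r^2$ and $\lambda'=\rho(z',r)/r^2$ are at least $1$ and satisfy $|\lambda'^2-\lambda^2|\leq\lambda$. Consequently,
\begin{equation}\label{eq:inclusions}
Q_r(\zeta')\subset Q_{3r}(\zeta)\quad\text{and}\quad B_r(z)\subset B_{4r}(z'),\quad\forall\,\zeta'=(t',z')\in Q_r(\zeta).
\end{equation}

\begin{lem}[Exit estimate]\label{lem:exit}
Suppose $X$ solves the martingale problem relative to some filtration. Let $\tau\leq\tau'$ be stopping times with $(\tau,X_\tau)\in K$, and let $r\leq r_0$. The probability that $(s,X_s)$ leaves $Q_r(\tau,X_\tau)$ during $[\tau,\tau']$ is at most $Cr^{-2}\EE[\tau'-\tau]$.
\end{lem}

\begin{proof}
The function $\phi(s,z')=(s-t)/r^2+|z'-z|^2/\rho(z,r)^2$ vanishes at $(t,z)$ and is at least $1$ on exit from $Q_r(t,z)$. By \eqref{eq:rho}, $\sL\phi\leq Cr^{-2}$ on that cylinder. Apply It\^o's formula with $(t,z)=(\tau,X_\tau)$.
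\end{proof}

We recall the Krylov--Safonov estimate in a form due to Krylov \cite{Kr12}; see \cite{FS} for its elliptic predecessor. Let $B$ be the open unit ball of $\RR^n$.

\begin{thm}[Lower bound for supersolutions]\label{thm:krylov}
Let $\gamma\in(0,1)$ and let $\hat a,\hat b$ be Borel functions on $(0,1)\times B$ with
\begin{equation}\label{eq:uniform}
\gamma I\leq\hat a\leq\gamma^{-1}I,\qquad|\hat b|\leq\gamma^{-1}.
\end{equation}
Let $h\geq0$ be continuous on $[0,1]\times\bar B$ and of class $C^{1,2}$ inside. Suppose that $g:=-h_t-\frac12\hat a^{ij}h_{z_iz_j}-\hat b^ih_{z_i}$ is non-negative and $|\{g\geq1\}|\geq\gamma$. Then $h(0,z)\geq c(n,\gamma)>0$ for $|z|\leq1-\gamma$.
\end{thm}

The following standard consequence is derived in Appendix \ref{sec:aux}.

\begin{cor}\label{cor:krylov}
Let $U\subset B$ be open and convex. Let $Y$ be an It\^o process starting from a point of $U$ at distance at least $\gamma$ from $\partial U$, and let $\tau$ be the minimum of $1$ and its exit time from $U$. Suppose its covariance and drift processes obey \eqref{eq:uniform} up to time $\tau$. Then $\EE\int_0^\tau1_\Gamma(s,Y_s)\,ds\geq c(n,\gamma)>0$ for every Borel set $\Gamma\subset(0,1)\times U$ with $|\Gamma|\geq\gamma$.
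\end{cor}

\begin{prop}[Occupation estimate]\label{prop:occupation}
For each $\gamma>0$ there is $c_\gamma>0$ with the following property. Let $\zeta=(t,z)\in K$ and $r\leq r_0$, and let $\tau$ be the exit time of $(s,X_s)$ from $Q_r(\zeta)$. If $\Gamma\subset Q_r(\zeta)$ is Borel and $|\Gamma|\geq\gamma|Q_r(\zeta)|$, then under every law in $\sM(\zeta)$,
\[
\EE\int_t^\tau1_\Gamma\,ds\geq c_\gamma r^2.
\]
In particular, $\Gamma$ is visited before time $\tau$ with probability at least $c_\gamma$.
\end{prop}

\begin{proof}
Put $\rho=\rho(z,r)$, $\kappa=r^2/\rho\leq1$, and $Y_s=(X_{t+r^2s}-z)/\rho$. While $Y\in B$ and $s\leq2$, this process has covariance $\hat a=r^2a/\rho^2\leq4\nu^{-1}I$ and drift $\kappa b$. The rescaled set $\hat\Gamma\subset[0,1)\times B$ has measure at least $c\gamma$.

If $\sX=\RR^n$, then $\hat a\geq\nu I/2$. If $\sX=\bar\HH$ and $y>3r^2$, then $\kappa<1/2$ and $\hat a\geq\nu(1-\kappa^2-\kappa)I\geq\nu I/4$. In both cases Corollary \ref{cor:krylov} applies directly.

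Suppose now that $y\leq3r^2$. Then $\kappa\geq1/2$, and the height of $B_r(z)$ is at most $5r^2\leq\nu$. Hence $H:=Y^n+y/\rho\geq0$ has drift at least $\nu/2$, and $\hat a\geq\nu HI/2$. For small $\eta>0$, let $\sigma$ be the first time $s$ at which $H_s\geq\eta$, or $|Y_s|=1/2$, or $s=\sqrt\eta$. The drift bound gives $\EE\sigma\leq2\eta/\nu$, so
\[
P(\sigma=\sqrt\eta)\leq C\sqrt\eta,\qquad P(|Y_\sigma|=1/2)\leq4\EE|Y_\sigma|^2\leq C\eta.
\]
Thus $H_\sigma\geq\eta$ with probability at least $1/2$ if $\eta$ is small. Let $U=B\cap\{H>\eta/2\}$. If $\eta$ is also small in terms of $\gamma$, then $(\sqrt\eta,1)\times U$ contains at least half of $\hat\Gamma$. We conclude by conditioning at time $\sigma$ and applying Corollary \ref{cor:krylov} in $U$.
\end{proof}

\section{Existence of Markov solutions and H\"older continuity}\label{sec:existence}

In this section we prove the existence part of Theorem \ref{thm:main}, and show that Theorem \ref{thm:holder} holds for \emph{every} Markov law in $\sP(\mu)$. We start from a known fact, recalled in Appendix \ref{sec:aux}.

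\begin{lem}\label{lem:compact}
If $\mu$ is admissible, then $\sP(\mu)$ is non-empty and weakly compact.
\end{lem}

\subsection{Restarting at Poisson times}
Fix $P\in\sP(\mu)$. Disintegrating $dt\,P(d\omega)$ with respect to $(t,X_t)$ gives a Borel kernel $(P_\zeta)_{\zeta\in E}$ such that, for a.e.\ $t$, the measure $P_{t,X_t}$ is the conditional law of $(X_{s\vee t})_{s\geq0}$ given $X_t$. Martingale identities after time $t$ survive this conditioning, and countably many of them characterize the martingale problem. Hence $P_\zeta\in\sM(\zeta)$ for $\fm$-a.e.\ $\zeta$.

\begin{lem}\label{lem:good}
Every Borel set of full $\fm$-measure contains a Borel set $E_*$, of full $\fm$-measure and full Lebesgue measure in $E$, such that
\[
P_\zeta\in\sM(\zeta)\quad\text{and}\quad\EE_\zeta\int_t^\infty1_{E\setminus E_*}\,ds=0,\quad\forall\,\zeta=(t,z)\in E_*.
\]
\end{lem}

\begin{proof}
Let $A_0$ be a Borel subset of the given set, of full $\fm$-measure, on which $P_\zeta\in\sM(\zeta)$. Define
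\[
A_{j+1}=\Big\{\zeta\in A_j:\EE_\zeta\int_t^\infty1_{E\setminus A_j}\,ds=0\Big\}.
\]
Under $P$ the path spends no time in an $\fm$-null set, so by induction each $A_j$ has full $\fm$-measure. Then $E_*=\bigcap_jA_j$ has full $\fm$-measure and the displayed properties.

If $\zeta\in E_*\cap K$, then Proposition \ref{prop:occupation} shows that $Q_{r_0}(\zeta)\setminus E_*$ is Lebesgue-null. This cylinder contains all $(t',z')\in E$ with $0<t'-t<r_0^2$ and $|z'-z|<r_0^2$. Given any $\zeta'\in E$, choose $\zeta\in E_*$ with an earlier time coordinate, and let $K$ be a neighborhood of the segment from $\zeta$ to $\zeta'$. In finitely many steps along this segment we reach a point of $E_*$ whose cylinder is a neighborhood of $\zeta'$. Therefore $E\setminus E_*$ is Lebesgue-null.
\end{proof}

For $k\geq1$ and $\zeta=(t,z)\in E_*$, we define a law $P^k_\zeta$ as follows. Sample the times $\tau_1<\tau_2<\cdots$ of a Poisson process of rate $k$ on $(t,\infty)$, and put $\tau_0=t$. On $[\tau_j,\tau_{j+1}]$, let $X$ follow $P_{\zeta_j}$, where $\zeta_j:=(\tau_j,X_{\tau_j})$. By Lemma \ref{lem:good}, all $\zeta_j$ lie in $E_*$ a.s.

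Given the clock, this is a concatenation of solutions at deterministic times. Moreover, the conditional law of the path up to time $s$ depends only on the clock up to time $s$. Hence, in the joint filtration, $X$ solves the martingale problem and the clock is a Poisson process of rate $k$.

We define $P^k$ in the same way, starting at time $0$ and following $P$ until $\tau_1$. Restarting preserves the marginals, so the law of $X$ under $P^k$ belongs to $\sP(\mu)$. If $P$ is Markov, this law is $P$ itself.

\subsection{Oscillation estimates}
Let $T$ and $F$ be as in Theorem \ref{thm:holder}, and put $u^k(\zeta):=\EE^k_\zeta F$ for $\zeta\in E_*\cap E_T$.

\begin{prop}[Oscillation estimate]\label{prop:osc}
For each compact $K\subset E_T$ there are $\alpha_0\in(0,1)$ and $C$ such that
\[
\osc_{Q_r(\zeta_*)\cap E_*}u^k\leq C\Big(r^{\alpha_0}+\frac1{kr^2}\Big),\quad\forall\,\zeta_*\in K,\ r\leq r_0,\ k\geq1.
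\]
\end{prop}

\begin{proof}
Denote the left-hand side by $\omega(r)$ and write $\zeta_*=(t_*,z_*)$. By iteration, it suffices to find $q<1$ such that
\begin{equation}\label{eq:decay}
\omega(r)\leq q\,\omega(40r)+C/(kr^2).
\end{equation}
Since $\omega\leq2$, we may assume $kr^2\geq1$. Let $\bar u$ be the supremum of $u^k$ on $Q_{40r}(\zeta_*)\cap E_*$, and let $Q^+=[t_*+r^2,t_*+2r^2)\times B_r(z_*)$. Replacing $F$ by $-F$ if necessary, we may assume that
\[
\Gamma:=\{u^k\leq\bar u-\omega(40r)/2\}\cap Q^+\cap E_*
\]
has measure at least $|Q^+|/2$.

Fix $\zeta=(t,z)\in Q_r(\zeta_*)\cap E_*$. By \eqref{eq:rho} and \eqref{eq:inclusions}, we have $\Gamma\subset Q_{4r}(\zeta)\subset Q_{12r}(\zeta_*)$ and $|\Gamma|\geq c|Q_{4r}(\zeta)|$. Let $\tau$ be the exit time from $Q_{4r}(\zeta)$, and let $\sigma$ be the first $\tau_j$ with $\zeta_j\in\Gamma$. The number of restarts in $\Gamma$ has compensator $k\int1_\Gamma\,ds$, so
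\[
k\,\EE^k_\zeta\int_t^{\sigma\wedge\tau}1_\Gamma\,ds=P^k_\zeta(\sigma\leq\tau).
\]
Proposition \ref{prop:occupation} now gives
\[
cr^2\leq\EE^k_\zeta\int_t^\tau1_\Gamma\,ds\leq(k^{-1}+16r^2)P^k_\zeta(\sigma\leq\tau),
\]
and hence $P^k_\zeta(\sigma\leq\tau)\geq c_1:=c/17$.

Let $\tau'$ be the first restart time with $\tau'\geq\tau$, so that $\EE^k_\zeta[\tau'-\tau]\leq1/k$. Since $(\tau,X_\tau)\in Q_{13r}(\zeta_*)$, Lemma \ref{lem:exit} and \eqref{eq:inclusions} show that $(\tau',X_{\tau'})\in Q_{40r}(\zeta_*)$, except on an event of probability at most $C/(kr^2)$.

At any restart time before $T$, the conditional expectation of $F$ is the value of $u^k$ at the restart point. Conditioning at the restart time $\sigma\wedge\tau'$, we obtain
\[
u^k(\zeta)\leq\bar u-c_1\omega(40r)/2+C/(kr^2).
\]
This proves \eqref{eq:decay} with $q=1-c_1/2$.
\end{proof}

We shall also need a version with a source term.

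\begin{lem}\label{lem:source}
Let $v\in C(E_T)$ and $\Lambda\geq0$. Suppose that, for each $\zeta$ in a dense subset of $E_T$, there is a law in $\sM(\zeta)$ under which $v(s,X_s)$ is a local martingale plus $\int g\,ds$, where $|g|\leq\Lambda$ on $K'$. Then, for some $\alpha_0\in(0,1)$,
\[
\osc_{Q_{\delta r}(\zeta_*)}v\leq C\delta^{\alpha_0}\Big(\osc_{Q_r(\zeta_*)}v+\Lambda r^2\Big),\quad\forall\,\zeta_*\in K,\ r\leq r_0,\ \delta\in(0,1].
\]
\end{lem}

\begin{proof}
Define $\omega$, $\Gamma$, and $\tau$ as above, with $v$ in place of $u^k$. Replace $\Gamma$ by a compact subset of measure at least $|Q^+|/3$, and stop on reaching it or at time $\tau$. Proposition \ref{prop:occupation}, optional stopping, and continuity of $v$ give $\omega(r)\leq q\,\omega(40r)+16\Lambda r^2$ with $q<1$. Iteration gives the result.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of existence in Theorem \ref{thm:main} and of Theorem \ref{thm:holder}]
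By Lemma \ref{lem:compact}, along a subsequence the laws of $X$ under $P^k$ converge to some $P^\infty\in\sP(\mu)$. Fix $T$ and $F$. By Proposition \ref{prop:osc} and a diagonal argument, a further subsequence of $u^k$ converges, uniformly on $K\cap E_*$ for every compact $K\subset E_T$, to a function $u\in C(E_T)$ with $\osc_{Q_r}u\leq Cr^{\alpha_0}$ locally. The cylinder $Q_r(t-r^2/2,z)$ contains all points of $E$ within distance $r^2/2$ of $(t,z)$. Thus $u$ obeys the H\"older bound in Theorem \ref{thm:holder} with $\alpha=\alpha_0/2$.

Let $0<s<T$ and let $\Phi$ be bounded, continuous, and $\sF_s$-measurable. If $\sigma$ is the first restart time after $s$, then
\[
\EE^k[\Phi F]=\EE^k[\Phi\,u^k(\sigma,X_\sigma);\sigma<T]+o(1).
\]
The laws of $X$ are tight and $\sigma\to s$ in probability. Hence
\begin{equation}\label{eq:limit}
\lim_k\EE^k[\Phi F]=\EE^\infty[\Phi\,u(s,X_s)].
\end{equation}
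If $F=f(X_T)$ with $f\in C_b(\sX)$, the left-hand side is $\EE^\infty[\Phi F]$. Therefore $P^\infty$ is Markov, the case $s=0$ being trivial.

If $P$ is itself Markov, then the law of $X$ under each $P^k$ is $P$. In that case \eqref{eq:limit} gives $\EE[F\mid\sF_s]=u(s,X_s)$ with no continuity assumption on $F$. This martingale has continuous paths on $(0,T)$, so \eqref{eq:strong} follows by optional stopping.
\end{proof}

\section{Poincar\'e inequality and weighted Sobolev regularity}\label{sec:poincare}

Throughout this section $P\in\sP(\mu)$ is Markov, $f\in C_b(\sX)$, and $u\in C_b(E_T)$ is the function from \S\ref{sec:existence} with
\[
U_s:=u(s,X_s)=\EE[f(X_T)\mid\sF_s],\quad0<s<T.
\]
For vector fields on $E_T$ we use the seminorm $\|p\|_a^2:=\int_{E_T}|p|_a^2\,d\fm$.

\begin{lem}[Stochastic gradient]\label{lem:xi}
There is a Borel vector field $\xi$ on $E_T$ with $\|\xi\|_a<\infty$ such that
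\begin{equation}\label{eq:xi}
d\langle U,M\rangle_s=(a\xi)(s,X_s)\,ds.
\end{equation}
For $\fm$-a.e.\ $\zeta=(t,z)\in E_T$, the process $U$ is a $P_\zeta$-martingale on $[t,T)$ and \eqref{eq:xi} holds under $P_\zeta$.
\end{lem}

\begin{proof}
The Kunita--Watanabe decomposition gives a predictable process $h$ with $d\langle U,M\rangle=ah\,ds$ and $\EE\int_0^T|h|_a^2\,ds\leq\sup f^2$. For a.e.\ $s$, the variable $a(s,X_s)h_s$ is a.s.\ the right derivative of $\langle U,M\rangle$ at $s$. Up to null sets it is therefore measurable with respect to both $\sF_s$ and $\sigma(X_{s'}:s'\geq s)$. By the Markov property it is a function of $X_s$.

Taking the conditional expectation given $(s,X_s)$ under $ds\,P(d\omega)$, we obtain a Borel function $g$ with $ah=g(s,X_s)$ a.e. Put $\xi=a^{-1}g$ where $\vartheta>0$, and $\xi=0$ elsewhere.

The martingale property survives conditioning on $X_t$. So does \eqref{eq:xi}, because the covariation is an almost sure, locally uniform limit of sums over a suitable deterministic sequence of partitions.
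\end{proof}

We choose $E_*$ in Lemma \ref{lem:good} so that the last assertion of Lemma \ref{lem:xi} holds for all $\zeta\in E_*\cap E_T$. For such $\zeta=(t,z)$ and for $p\in\RR^n$, define
\begin{align*}
D_p(\zeta,r)&:=\sup_{(t',z')\in Q_r(\zeta)}|u(t',z')-u(t,z)-p\cdot(z'-z)|,\\
S_p(\zeta,r)&:=\Big(\EE_\zeta\int_t^{t+9r^2}|\xi-p|_a^2\,ds\Big)^{1/2}.
\end{align*}

\begin{prop}[Poincar\'e inequality]\label{prop:poincare}
Let $K\subset E_T$ be compact. For all $\zeta\in K\cap E_*$, $p\in\RR^n$, and $r\leq r_0$,
\begin{equation}\label{eq:poincare}
D_p(\zeta,r)\leq\tfrac16D_p(\zeta,3r)+C\big(S_p(\zeta,r)+|p|r^2\big).
\end{equation}
\end{prop}

\begin{proof}
Put $v(t',z')=u(t',z')-u(\zeta)-p\cdot(z'-z)$ and $H=D_p(\zeta,3r)+|p|r^2$. If $|v|\leq H/6$ on $Q_r(\zeta)$, we are done. By symmetry we may thus suppose that $v(\zeta')>H/6$ at some $\zeta'\in Q_r(\zeta)$. It is then enough to prove
\begin{equation}\label{eq:H}
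H\leq C\big(S_p(\zeta,r)+|p|r^2\big).
\end{equation}
Let $\tau$ be the exit time from $Q_{3r}(\zeta)$.

\setcounter{step}{0}
\begin{step}[A cylinder which every solution may visit]
Lemma \ref{lem:source} applies to $v$ with $g=-p\cdot b$, and $Q_r(\zeta')\subset Q_{3r}(\zeta)$. Hence the oscillation of $v$ on $Q_{\delta r}(\zeta')$ is at most $C\delta^{\alpha_0}H$. For a fixed small $\delta$ we obtain $v>H/8$ on $\Gamma:=Q_{\delta r}(\zeta')$. Since $|\Gamma|\geq c|Q_{3r}(\zeta)|$, Proposition \ref{prop:occupation} gives $c_0>0$ such that
\begin{equation}\label{eq:visit}
\tilde P(\Gamma\text{ is visited before }\tau)\geq c_0,\quad\forall\,\tilde P\in\sM(\zeta).
\end{equation}
\end{step}

\begin{step}[Change of measure]
Under $P_\zeta$ we have $v(s,X_s)=N_s+R_s$, where
\[
N_s=U_s-U_t-\int_t^s\xi\cdot dM,\qquad R_s=\int_t^s(\xi-p)\cdot dM-\int_t^sp\cdot b\,ds'.
\]
By \eqref{eq:xi}, $N$ is a continuous local martingale with $\langle N,M\rangle=0$. Let $\sigma$ be the minimum of $\tau$ and the first time at which $|R|=H/16$. Then $|N|\leq2H$ on $[t,\sigma]$. For $\lambda>0$, the process
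\[
Z_s=\exp\Big(-\frac\lambda HN_{s\wedge\sigma}-\frac{\lambda^2}{2H^2}\langle N\rangle_{s\wedge\sigma}\Big)
\]
is therefore a martingale bounded by $e^{2\lambda}$. Put $\tilde P=Z_\sigma P_\zeta$. Because $\langle N,M\rangle=0$, Girsanov's theorem shows that $\tilde P\in\sM(\zeta)$, however large $\lambda$ is.
\end{step}

\begin{step}[Conclusion]
If $N$ reaches $H/16$ by time $\sigma$, then $Z\leq e^{-\lambda/16}$ at that moment. This event thus has $\tilde P$-probability at most $e^{-\lambda/16}$.

Let $A=\{\sup_{[t,\tau]}|R|\geq H/16\}$. Outside $A$ we have $\sigma=\tau$, and a visit to $\Gamma$ before $\tau$ forces $N>H/16$. By \eqref{eq:visit},
\[
c_0\leq e^{-\lambda/16}+\tilde P(A)\leq e^{-\lambda/16}+e^{2\lambda}P_\zeta(A).
\]
Choosing $\lambda$ with $e^{-\lambda/16}=c_0/2$, we find $P_\zeta(A)\geq c$. The inequalities of Chebyshev and Doob then give
\[
H^2\leq C\,\EE_\zeta\sup_{[t,\tau]}R^2\leq C\big(S_p(\zeta,r)^2+|p|^2r^4\big).
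\]
\end{step}
This proves \eqref{eq:H}, and with it the proposition.
\end{proof}

We next introduce a mollifier adapted to the cylinders. Choose a smooth function $\eta(s,h)$ with compact support in $(0,1)\times\{|h|<1,\ h_n>0\}$ such that $\int\eta=1$ and $\int h\,\eta=0$. It necessarily changes sign. For $r\leq r_0$ and $(t,z)$ near $K$, set
\[
u_r(t,z):=\int u\big(t+r^2s,z+\rho(z,r)h\big)\,\eta(s,h)\,ds\,dh.
\]
This operation is linear and fixes affine functions of $z$. The function $u_r$ is smooth up to the boundary of $\sX$.

\begin{prop}[Weighted Sobolev regularity]\label{prop:sobolev}
For each compact $K\subset E_T$, with all norms taken in $L^2(K,\fm)$,
\begin{equation}\label{eq:sobolev}
r^{-1}\|u_r-u\|+\big\||\nabla u_r-\xi|_a\big\|+r\|\sL u_r\|\to0\quad\text{as }r\downarrow0.
\end{equation}
\end{prop}

\begin{proof}
Let $p$ be a continuous vector field with compact support in $E_T$. Write $D(\zeta,r)=D_{p(\zeta)}(\zeta,r)$ and $S(\zeta,r)=S_{p(\zeta)}(\zeta,r)$. By the definition of $P_\zeta$,
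\[
\|S(\cdot,r)\|^2\leq\int_0^{9r^2}\EE\int_l^T|\xi(s,X_s)-p(s-l,X_{s-l})|^2_{a(s,X_s)}\,ds\,dl.
\]
By \eqref{eq:integrable} and dominated convergence, the expectation tends to $\|\xi-p\|_a^2$ as $l\downarrow0$.

Put $J(r)=\|D(\cdot,r)\|/r$. Taking norms in \eqref{eq:poincare} gives
\[
J(r)\leq\tfrac12J(3r)+C\|\xi-p\|_a+o(1),
\]
where $C$ is independent of $p$. The function $J$ is bounded on intervals away from $0$, so iteration yields
\begin{equation}\label{eq:J}
\limsup_{r\downarrow0}J(r)\leq2C\|\xi-p\|_a.
\end{equation}

With $\rho=\rho(z,r)$, the kernel of the mollifier is
\[
r^{-2}\rho^{-n}\eta\big((t'-t)/r^2,(z'-z)/\rho\big).
\]
It is supported in $Q_r(\zeta)$, and we have $|\nabla\rho|\leq1$ and $|\nabla^2\rho|\leq1/\rho$. Fix $\zeta$, subtract the affine function $u(\zeta)+p(\zeta)\cdot(z'-z)$ from $u$, and differentiate the kernel. At $\zeta$ we obtain
\[
|u_r-u|+\rho|\nabla u_r-p|+\rho^2|\nabla^2u_r|+r^2|\partial_tu_r|\leq CD(\zeta,r).
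\]
Since $\rho\geq r^2$ and $\rho\geq r\sqrt\vartheta$, it follows that
\[
r^{-1}|u_r-u|+|\nabla u_r-p|_a+r|\sL u_r|\leq CD(\zeta,r)/r+Cr|p|.
\]
By \eqref{eq:J}, the upper limit of the expression in \eqref{eq:sobolev} is at most $C\|\xi-p\|_a$. This can be made arbitrarily small: truncate $\xi$, and approximate the truncation in $L^2(|a|\,\fm)$.
\end{proof}

\section{Uniqueness and martingale representation}\label{sec:uniqueness}

Let $P$, $u$, and $\xi$ be as in \S\ref{sec:poincare}. Applying the product rule to $U_s\phi(s,X_s)$ and using \eqref{eq:xi}, we obtain the variational equation
\begin{equation}\label{eq:variational}
\int\big(u\,\sL\phi+\langle\xi,\nabla\phi\rangle_a\big)\,d\fm=0,\quad\forall\,\phi\in C_0^\infty((0,T)\times\RR^n).
\end{equation}
The test functions need not vanish on the degenerate boundary. The law $P$ enters the form of this equation only through its marginals.

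\begin{proof}[Proof of uniqueness in Theorem \ref{thm:main}]
Let $P,P'\in\sP(\mu)$ be Markov. Fix $T>0$ and $f\in C_b(\sX)$, and let $(u,\xi)$ and $(u',\xi')$ be the corresponding pairs. By linearity, $(w,\psi):=(u-u',\xi-\xi')$ satisfies \eqref{eq:sobolev} and \eqref{eq:variational}.

Let $\chi\in C_0^\infty((0,T)\times\RR^n)$. We use the product rule $\sL(gh)=g\sL h+h\sL g+\langle\nabla g,\nabla h\rangle_a$. Taking $\phi=\chi w_r$ in \eqref{eq:variational} gives
\begin{multline*}
\int\big(\chi w\sL w_r+ww_r\sL\chi+w\langle\nabla\chi,\nabla w_r\rangle_a\\
+\chi\langle\psi,\nabla w_r\rangle_a+w_r\langle\psi,\nabla\chi\rangle_a\big)\,d\fm=0.
\end{multline*}
Taking $\phi=\frac12\chi w_r^2$ in \eqref{eq:forward} gives
\[
\int\big(\chi w_r\sL w_r+\tfrac12w_r^2\sL\chi+w_r\langle\nabla\chi,\nabla w_r\rangle_a+\tfrac12\chi|\nabla w_r|_a^2\big)\,d\fm=0.
\]
We subtract the second identity from the first. By \eqref{eq:sobolev},
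\[
\int\chi(w-w_r)\sL w_r\,d\fm=o(r)\,o(1/r)\to0,
\]
and all other terms converge. Hence
\begin{equation}\label{eq:energy}
\int\big(w^2\sL\chi+\chi|\psi|_a^2+2w\langle\psi,\nabla\chi\rangle_a\big)\,d\fm=0.
\end{equation}

Choose $\chi=\theta(t)\varphi(z/R)^2$, where $0\leq\theta\in C_0^\infty(0,T)$, the function $\varphi\in C_0^\infty(\RR^n)$ equals $1$ near the origin, and $R\geq1$. Completing the square in \eqref{eq:energy}, we find
\[
\int w^2\theta'\varphi(z/R)^2\,d\fm\leq\frac{C(\theta,\varphi,f)}R\int_{E_T}(|a|+|b|)\,d\fm.
\]
Letting $R\to\infty$ shows that the continuous function $e(t):=\int w(t,\cdot)^2\,d\mu_t$ is non-decreasing on $(0,T)$.

As $t\uparrow T$, martingale convergence and continuity of paths give
\[
\int|u(t,\cdot)-f|^2\,d\mu_t=\EE|U_t-f(X_t)|^2\to0,
\]
and likewise for $u'$. Thus $e(t)\to0$, and so $e\equiv0$. The Markov laws $P$ and $P'$ therefore have the same marginals and the same transition probabilities between positive times. By continuity of paths, $P=P'$.
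\end{proof}

\begin{rmk}[Convergence of the restarted laws]
Uniqueness shows that no subsequence is needed in \S\ref{sec:existence}. For every $P\in\sP(\mu)$, the laws of $X$ under $P^k$ converge to $P^\mu$.
\end{rmk}

\begin{proof}[Proof of Theorem \ref{thm:rep}]
With $f$, $u$, and $\xi$ as above, put $dN=dU-\xi\cdot dM$. We first show that $N$ is constant. Let $\chi\in C_0^\infty((0,T)\times\RR^n)$ and $V_s=(\chi(u-u_r))(s,X_s)$. By It\^o's formula,
\[
\chi\,dN=dV-g_r\cdot dM-g'_r\,ds,
\]
where
\begin{align*}
g_r&=\chi(\xi-\nabla u_r)+(u-u_r)\nabla\chi,\\
g'_r&=-\chi\sL u_r+(u-u_r)\sL\chi+\langle\nabla\chi,\xi-\nabla u_r\rangle_a.
\end{align*}
All terms are understood to vanish for times outside $(0,T)$. Integrate over $[t,t+r^2]$, square, take expectations, and integrate over $t\in\RR$. This gives
\[
r^2\,\EE\int\chi^2\,d\langle N\rangle\leq12\|\chi(u-u_r)\|_{L^2(\fm)}^2+3r^2\|g_r\|_a^2+3r^4\|g_r'\|_{L^2(\fm)}^2.
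\]
The right-hand side is $o(r^2)$ by \eqref{eq:sobolev}. Hence $d\langle N\rangle=0$, and
\[
f(X_T)=u(s,X_s)+\int_s^T\xi\cdot dM,\quad0<s<T.
\]

Since $u(s,\cdot)\in C_b(\sX)$, backward induction gives the representation for every product $\Phi f_1(X_{t_1})\cdots f_j(X_{t_j})$, where $s<t_1<\dots<t_j\leq T$, the $f_i$ belong to $C_b(\sX)$, and $\Phi$ is bounded and $\sF_s$-measurable. These products span a dense subspace of $L^2(\sF_T)$, and the representable variables form a closed subspace.
\end{proof}

\section{Non-uniqueness in the plane}\label{sec:plane}

We construct the coefficients together with several solutions to the forward equation. On $(0,\infty)\times\RR^2$, put $z_0=t$ and
\[
\mathrm D_0=\partial_t,\qquad\mathrm D_1=-\tfrac12\partial_{z_1}^2,\qquad\mathrm D_2=-\tfrac12\partial_{z_2}^2.
\]
A \emph{state} is a pair $S=(v,\tilde v)\in\RR^3\times\RR^3$, with components indexed by $0,1,2$. Its \emph{mass} is $v_0+v_1+v_2$. A field of states is \emph{closed} if $\sum_i\mathrm D_iv_i=\sum_i\mathrm D_i\tilde v_i=0$. Let
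\[
V=\{v\in(0,\infty)^3:\max_iv_i<14\min_iv_i\},\qquad\sK=\{(v,cv):v\in V,\ |c|<1\}.
\]
If a closed field takes values in $\sK$, then the functions $v_0+\theta\tilde v_0$, for $|\theta|\leq1$, are non-negative solutions to one and the same forward equation, with $a=\operatorname{diag}(v_1/v_0,v_2/v_0)$ and $b=0$. We seek such a field with $\tilde v_0\not\equiv0$.

\subsection{A staircase laminate}
Two states are \emph{compatible} if they have the same pair $(v_i,\tilde v_i)$ for some $i$. We write $[v;g]$ for the state with $\tilde v_i=g_iv_i$. A scalar appearing in $g$ stands for the constant vector.

A state is \emph{standard} if, after a permutation of the indices, it has the form
\begin{equation}\label{eq:standard}
[\lambda(1,1,\tfrac23);\ c+s(1,-1,0)],\qquad\lambda>0,\quad|c|+10|s|<1.
\end{equation}
Let $\sH$ be the smallest set which contains $\sK$, the standard states, and the segment between any two of its compatible elements. Thus each $S\in\sH$ is the root of a finite binary \emph{tree}, in which every interior node is a convex combination of its two compatible children, and every leaf is standard or lies in $\sK$. The \emph{weighted mass} of a leaf is its mass times its coefficient in the resulting convex combination for $S$.

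The set $\sH$ is a cone, and by convexity
\begin{equation}\label{eq:hull}
\sH\subset\{(v,\tilde v):v\in V,\ |\tilde v_i|<v_i\text{ for all }i\}.
\end{equation}

\begin{lem}\label{lem:laminate}
The set $\sH$ is open. Each of its elements has trees in which the total weighted mass of the leaves outside $\sK$ is arbitrarily small.
\end{lem}

\begin{proof}
We begin with an explicit splitting.

\setcounter{step}{0}
\begin{step}[Splitting a standard state]
The state \eqref{eq:standard} is the midpoint of
\begin{align*}
S_+&=[\lambda(\tfrac{14}9,\tfrac49,\tfrac23);\ c+s(\tfrac32,\tfrac34,0)],\\
S_-&=[\lambda(\tfrac49,\tfrac{14}9,\tfrac23);\ c-s(\tfrac34,\tfrac32,0)],
\end{align*}
which agree at the index $2$. Furthermore,
\begin{align*}
S_+&=\tfrac5{14}\,[\tfrac{14}9\lambda(1,\tfrac23,1);\ c+\tfrac35s+\tfrac9{10}s(1,0,-1)]\\
&\quad+\tfrac9{14}\,[\tfrac{14}9\lambda(1,\tfrac2{27},\tfrac19);\ c+\tfrac32s],
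\end{align*}
and these two states agree at the index $0$. The second lies in $\sK$. The first is standard, with $c'=c+\frac35s$ and $s'=\frac9{10}s$, because $|c'|+10|s'|\leq|c|+10|s|$. We split $S_-$ in the same way, exchanging the indices $0$ and $1$ and the sign of $s$.

The new standard leaves carry $5/9$ of the original mass. Repeating the splitting proves the second assertion of the lemma.
\end{step}

\begin{step}[States near $\sK$]\label{step:near}
Let $S=(v,\tilde v)$ be close to a given point of $\sK$, and put $c=\tilde v_0/v_0$. Fix $\lambda>0$ so small that $v':=v-\lambda(2,\frac53,\frac53)\in V$ for all such $S$. Define $s_1,s_2$ by
\[
\tilde v_1-cv_1=-\lambda(2s_1+\tfrac23s_2),\qquad\tilde v_2-cv_2=-\lambda(\tfrac23s_1+2s_2).
\]
Then $s_1$ and $s_2$ are small, and
\[
S=[\lambda(1,1,\tfrac23);\,c-s_1(0,2,1)]+[\lambda(1,\tfrac23,1);\,c-s_2(0,1,2)]+[v';\,c].
\]
The first two summands are standard and the third lies in $\sK$. Rescale each so that its pair with index $0$ becomes $(v_0,cv_0)$. This exhibits $S$ as a convex combination of three elements of $\sH$ which all agree at the index $0$. Hence $\sK$ lies in the interior of $\sH$.
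\end{step}

\begin{step}[Openness]
Compatibility is preserved by translations. Therefore the interior of $\sH$ contains the segment between any two of its compatible elements.

After $j$ splittings of \eqref{eq:standard}, the standard leaves have $|c_j|\leq|c|+10|s|<1$ and $|s_j|=(9/10)^j|s|$. Normalized so that $\lambda=1$, they approach a compact subset of $\sK$. By Step \ref{step:near} they are interior points for large $j$, so the state \eqref{eq:standard} is an interior point too.
\end{step}
By minimality, $\sH$ coincides with its interior.
\end{proof}

\subsection{Construction of the field}
By a \emph{perturbation in} an open set $O$ we mean a closed field in $C_0^\infty(O)$ with integral zero. Boxes are closed and have sides parallel to the axes.

\begin{lem}\label{lem:perturb}
Let $O$ be bounded and open. Let $S$ be a smooth, integrable, closed field on $O$ with values in $\sH$, and let $\eps>0$. By adding a perturbation in $O$ we can obtain a field with values in $\sH$, which takes values in $\sK$ on a finite union of boxes $F\subset O$, and whose mass has integral at most $\eps$ over $O\setminus F$.
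\end{lem}

\begin{proof}
We combine two local constructions.

\setcounter{step}{0}
\begin{step}[Making the field locally constant]\label{step:constant}
Consider a box with sides $r^2,r,r$ and lowest corner $\zeta_*=(t_*,z_*)$, lying in a fixed compact subset of $O$. Put $e=v-v(\zeta_*)$ and
\[
\phi_1=\int_{t_*}^te_1\,ds+\Psi(z),\qquad\phi_2=\int_{t_*}^te_2\,ds,
\]
where $\frac12\partial_{z_1}^2\Psi=e_0(t_*,\cdot)$, and $\Psi=\partial_{z_1}\Psi=0$ on $\{z_1=z_{*,1}\}$. Since $S$ is closed,
\[
e=\mathrm A(\phi_1,\phi_2):=(-\mathrm D_1\phi_1-\mathrm D_2\phi_2,\ \mathrm D_0\phi_1,\ \mathrm D_0\phi_2).
\]
On the box we have $\phi_j=O(r^3)$ and $\partial_{z_j}\phi_j=O(r^2)$, while $\partial_{z_j}^2\phi_j$ and $\partial_t\phi_j$ are $O(r)$.

Let $\chi$ be a fixed cutoff function rescaled to the box. Subtract $\mathrm A(\chi\phi_1,\chi\phi_2)$ from $v$, and treat $\tilde v$ likewise. This perturbation has size $O(r)$ and makes the field equal to $S(\zeta_*)$ on a sub-box where $\chi=1$. For small $r$ the values stay in the open set $\sH$.

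Using finitely many boxes with disjoint interiors, we obtain a field which is constant on each of finitely many boxes. These boxes carry all but an arbitrarily small part of the total mass.
\end{step}

\begin{step}[Realizing one splitting]\label{step:wave}
Suppose the field equals $\theta S_1+(1-\theta)S_2$ on a box, where $0<\theta<1$ and $S_1,S_2\in\sH$ agree at the index $i$. Write $S_1-S_2=(d,\tilde d)$, so that $d_i=\tilde d_i=0$.

Let $h$ be a smooth $1$-periodic function with mean zero and values in $[-\theta,1-\theta]$. We choose it equal to $1-\theta$ on an interval of length close to $\theta$, and to $-\theta$ on an interval of length close to $1-\theta$. Let $H_k(z_i)$ be the periodic solution with mean zero to $\mathrm D_iH_k=h(kz_i)$. For a cutoff function $\chi$ in the box, put
\[
e_j=d_j\mathrm D_i(\chi H_k)\quad(j\neq i),\qquad e_i=-\sum_{j\neq i}d_j\mathrm D_j(\chi H_k),
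\]
and define $\tilde e$ in the same way from $\tilde d$. Then $(e,\tilde e)$ is a perturbation, and
\[
(e,\tilde e)=\chi\,h(kz_i)(S_1-S_2)+O(1/k),
\]
with no error on a sub-box where $\chi=1$.

For large $k$, the new field takes values close to the segment $[S_1,S_2]$, and hence in $\sH$. It equals $S_1$ and $S_2$ on finite unions of boxes whose volume fractions are as close to $\theta$ and $1-\theta$ as we wish.
\end{step}

On each box from Step \ref{step:constant}, we apply Step \ref{step:wave} successively along a tree given by Lemma \ref{lem:laminate}. Let $F$ be the union of the boxes corresponding to leaves in $\sK$. With suitable choices, the mass on $F$ is within $\eps$ of the original total mass. Perturbations preserve the total mass, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Let $p$ be the heat kernel of planar Brownian motion started at $0$. The field $((p,p,p),0)$ is closed and takes values in $\sK$. By Step \ref{step:constant} of the preceding proof, we can make it equal to a constant $(v,0)$ on a small box in $G$.

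For small $\delta>0$, this constant is the midpoint of the compatible states $(v,\pm(\delta,0,0))\in\sH$. By Step \ref{step:near} in the proof of Lemma \ref{lem:laminate}, the first of them has a tree with a leaf $[v';\delta/v_0]\in\sK$ of positive weight. Realizing these splittings, we obtain a smooth closed field $S^0$ with values in $\sH$, and a box $F_0\subset G$ on which $S^0\in\sK$ and $\tilde v_0\neq0$.

Put $O_0=G\setminus F_0$. For $j\geq1$, apply Lemma \ref{lem:perturb} to $S^{j-1}$ on $O_{j-1}$ with $\eps=2^{-j}$. This gives $S^j$ and $F_j$, and we put $O_j=O_{j-1}\setminus F_j$. Both $S^j$ and $S^{j+1}$ have mass at most $2^{-j}$ on $O_j$, and they agree elsewhere. By \eqref{eq:hull},
\[
\|S^{j+1}-S^j\|_{L^1}\leq C2^{-j}.
\]
The limit $(v,\tilde v)$ is closed in the sense of distributions. It takes values in $\sK$ on $\bigcup_jF_j$, vanishes a.e.\ on $\bigcap_jO_j$, and equals $((p,p,p),0)$ outside $G$.

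For $i=1,2$, define $a_i=v_i/v_0$ on $\bigcup_jF_j$ and $a_i=1$ elsewhere. Then $\frac1{14}\leq a_i\leq14$, and almost everywhere
\[
v_i=a_iv_0,\qquad\tilde v_i=a_i\tilde v_0,\qquad|\tilde v_0|\leq v_0.
\]
For each $\theta\in[-1,1]$, the function $m^\theta=v_0+\theta\tilde v_0$ is therefore a non-negative solution to
\[
\partial_tm=\tfrac12\partial_{z_1}^2(a_1m)+\tfrac12\partial_{z_2}^2(a_2m)
\]
which equals $p$ outside $G$. The equation shows that $t\mapsto\int\phi\,m^\theta\,dz$ has an absolutely continuous version for each $\phi\in C_0^\infty(\RR^2)$, and that $\int m^\theta\,dz=1$ for a.e.\ $t$. Thus $m^\theta$ defines an admissible family $\mu^\theta$ with $\mu^\theta_0=\delta_0$. These families are distinct because $\tilde v_0\neq0$ on $F_0$. Theorems \ref{thm:main} and \ref{thm:holder} provide strong Markov solutions $P^\theta\in\sP(\mu^\theta)$.

Finally, $\bar P=\frac12(P^1+P^{-1})$ belongs to $\sP(\mu^0)$. Suppose that $\bar P=P^0$. Then $P^1$ has a bounded density process $Z$ with respect to $P^0$. Both laws agree with Wiener measure up to some time $s>0$, so Theorem \ref{thm:rep} gives $Z_t=1+\int_s^th\cdot dM$. Since $M$ is a martingale under both laws, we have $\langle Z,M\rangle=0$, and hence $h=0$. Then $P^1=P^0$, which is false. Therefore $\bar P$ and $P^0$ are distinct solutions with the same marginals.
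\end{proof}

\appendix
\section{Auxiliary results}\label{sec:aux}

\begin{proof}[Proof of Corollary \ref{cor:krylov}]
Suppose first that $U=B$. After halving $\gamma$, we may assume that $\Gamma$ is compact. Choose $g_j\in C_0^\infty((0,1)\times B)$ decreasing to $1_\Gamma$. Consider the Bellman equation
\[
\partial_th_j+\inf_{\hat a,\hat b}\big(\tfrac12\operatorname{tr}(\hat a\nabla^2h_j)+\hat b\cdot\nabla h_j\big)=-g_j,
\]
where the infimum is over all pairs satisfying \eqref{eq:uniform}, with zero terminal and lateral data. By the Evans--Krylov theory \cite{Kr87}, it has a solution $h_j\geq0$ which is continuous on the closed cylinder and classical inside.

A measurable choice of minimizers makes this a linear equation, so Theorem \ref{thm:krylov} gives $h_j(0,Y_0)\geq c$. It\^o's formula gives $h_j(0,Y_0)\leq\EE\int_0^\tau g_j(s,Y_s)\,ds$. We conclude by letting $j\to\infty$.

For general $U$, choose $\eta=\eta(n,\gamma)\leq\gamma$ such that the points of $U$ within distance $2\eta$ of $\partial U$ have measure at most $\gamma/2$. By a covering argument, there is $z_*\in U$ at distance at least $\eta$ from $\partial U$ such that
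\[
|\Gamma\cap\{|z-z_*|<\eta^2/16\}|\geq c(n,\gamma).
\]
Consider the ellipsoid centered at the midpoint of $[Y_0,z_*]$, with semi-axis $(|Y_0-z_*|+\eta)/2$ along this segment and $\eta/2$ in the other directions. It lies within distance $\eta/2$ of the segment, and hence in $U$. Its dilate by $1-\eta/5$ contains both $Y_0$ and the ball $\{|z-z_*|<\eta^2/16\}$. An affine map of the ellipsoid onto $B$ reduces the assertion to the first case.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:compact}]
The superposition principle \cite{Tr} states that a weakly continuous family of probability measures on $\RR^n$ satisfying \eqref{eq:integrable} and \eqref{eq:forward} is, on each bounded time interval, the family of marginals of a solution to the martingale problem. The paths stay in $\sX$, since they are continuous and $\sX$ is closed. Concatenating at integer times gives $\sP(\mu)\neq\varnothing$.

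Put $g=|a|+|b|$. For $P\in\sP(\mu)$, $A>0$, and stopping times $\tau\leq\tau'\leq(\tau+\delta)\wedge T$,
\[
\EE\int_\tau^{\tau'}g\,ds\leq A\delta+\int_{E_T\cap\{g>A\}}g\,d\fm.
\]
Aldous' criterion therefore shows that $\sP(\mu)$ is tight.

Weak limits have the marginals $\mu$. For $\phi\in C_0^\infty(\RR^n)$, the function $\sL\phi$ can be approximated in $L^1(E_T,\fm)$ by bounded continuous functions. The resulting error in $\int\sL\phi\,ds$ is small in $L^1$, uniformly over all laws with marginals $\mu$. Hence the martingale property of $\phi(X_t)-\int_0^t\sL\phi\,ds$ passes to weak limits, and $\sP(\mu)$ is closed.
\end{proof}

\end{document}
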